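\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=20truemm]{geometry}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ab}{\overline{a}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\vare}{\varepsilon}
\allowdisplaybreaks

\title{Maximum of gradient interface models in random external fields\\ at the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $\nabla\phi$ interface model on $[-N,N]^4\cap\Z^4$ with an even, uniformly convex potential. The external field is i.i.d., symmetric, and has variance $\sigma^2$ and finite exponential moments. Four is the critical dimension for the localization of this interface. We prove that the maximum, centered at
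$\frac{\sigma}{\pi\ab}(\log N-\frac{3}{16}\log\log N)$,
converges in law to a randomly shifted Gumbel variable. Here $\ab$ is the stiffness of the disordered interface. The random shift is given by a critical Gaussian multiplicative chaos which depends neither on the potential nor on the law of the field. We also show that the quenched law of the centered maximum converges in distribution.
\end{abstract}

\begin{center}{\small\bfseries Key words}
{\small Random interfaces, disordered systems, log-correlated fields, extreme values, homogenization.}
\end{center}

2020 Mathematics Subject Classification; 82B24, 82B44, 60K35, 60G70.

\section{Introduction}
\subsection{Model and result}

A quenched random field raises the critical dimension for the localization of an effective interface from two to four. The purpose of this paper is to determine the limit law of the maximal height at this critical dimension, when neither the interaction nor the disorder is Gaussian.

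We first define the model. For a bond $e=(x,x+e_i)$ of $\Z^4$ let $\nabla\phi(e)=\phi(x+e_i)-\phi(x)$. Let $\nabla^*$ be the adjoint of $\nabla$ and $\Delta=-\nabla^*\nabla$. For a finite set $D\subset\Z^4$ and $\eta\in\R^{\Z^4}$ define
\begin{equation*}
\mu_D^\eta(d\phi)=\frac1{Z_D^\eta}\exp\Bigl\{-\sum_{e\cap D\neq\emptyset}V(\nabla\phi(e))+\sum_{x\in D}\eta(x)\phi(x)\Bigr\}\prod_{x\in D}d\phi(x),
\end{equation*}
with $\phi\equiv0$ outside $D$. We write $\Lambda_r(x)=x+[-r,r]^4\cap\Z^4$, $\Lambda_N=\Lambda_N(0)$ and $\mu_N^\eta=\mu^\eta_{\Lambda_N}$. Our assumptions are the following.
\begin{enumerate}
\item[$(V)$] $V\in C^2(\R)$ is even, $0<c_-\le V''\le c_+<\infty$, and $|V''(s)-V''(t)|\le C|s-t|^\nu$ for some $\nu\in(0,1]$.
\item[$(A)$] Under $\mathbb P$ the variables $\eta(x)$ are i.i.d.\ and symmetric, with variance $\sigma^2>0$, and $\Eb[e^{\lambda\eta(0)}]<\infty$ for every $\lambda\in\R$.
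\end{enumerate}

Let us recall what is known. Gradient Gibbs measures for this model were studied in \cite{CK12}, \cite{CK15}, and the thermodynamic limit in \cite{D23}. Dario, Harel and Peled \cite{DHP} proved that on $\Z^d$ the variance of the height has order $N^{4-d}$ if $d\le3$, order $\log N$ if $d=4$, and order $1$ if $d\ge5$. The maximum was studied by Sakagawa \cite{Sak}. For quadratic $V$ and $d\ge5$ he found its leading order, which depends on the tail of $\eta(0)$. He raised the problems of treating non-quadratic potentials and of finding a limit law.

If $d=4$, $V$ is quadratic and $\eta$ is Gaussian, then the mean height is a version of the Gaussian membrane model. Kurt \cite{Kurt} found the leading order of the maximum of the membrane model. Schweiger \cite{Sch} proved its convergence in law by the criterion of Ding, Roy and Zeitouni \cite{DRZ}; see also \cite{GLZ}. For non-quadratic $V$, the closest works concern the two-dimensional model without disorder, where the leading order was found in \cite{BW} and tightness was studied in \cite{WZ}, \cite{SWZ}. For the disordered model in $d=4$ with non-quadratic $V$, we do not know of a result which identifies even the leading order.

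To describe the limit, let $Q=(-1,1)^4$ and let $p^Q_t$ be the kernel of $e^{t\Delta}$ for the continuum Dirichlet Laplacian on $Q$. For $\rho\in(0,1)$ let $\Xi_\rho$ be the smooth centered Gaussian field on $Q$, and $\cZ_\rho$ the random measure, defined by
\begin{equation*}
E[\Xi_\rho(u)\Xi_\rho(u')]=8\pi^2\int_{\rho^2}^\infty t\,p_t^Q(u,u')\,dt,\qquad
\cZ_\rho(du)=\sqrt{\log(1/\rho)}\,\rho^4e^{\sqrt8\,\Xi_\rho(u)}du .
\end{equation*}
As $\rho\to0$, $\cZ_\rho$ converges in law, for the vague topology, to a random measure $\cZ$ with $0<\cZ(Q)<\infty$ a.s. We verify this in Section 4. Up to a deterministic density, $\cZ$ is the critical Gaussian multiplicative chaos of $(-\Delta)^{-1}$ applied to white noise.

\begin{theorem}\label{thm1}
Let $d=4$ and assume $(V)$ and $(A)$. There exist $\ab\in[c_-,c_+]$ and $C^*\in(0,\infty)$, depending only on $V$ and the law of $\eta(0)$, such that the following holds with
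\begin{equation*}
b_N=\frac{\sigma}{\pi\ab}\Bigl(\log N-\frac3{16}\log\log N\Bigr),\qquad\lambda^*=\frac{8\pi\ab}{\sigma}.
\end{equation*}
\begin{enumerate}[$(i)$]
\item For every $z\in\R$,
\begin{equation*}
\lim_{N\to\infty}\Eb\Bigl[\mu_N^\eta\bigl(\max_{x\in\Lambda_N}\phi(x)\le b_N+z\bigr)\Bigr]
=E\bigl[\exp\{-C^*\cZ(Q)e^{-\lambda^*z}\}\bigr].
\end{equation*}
More generally, for every continuous $v:\overline Q\to\R$,
\begin{equation}\label{main}
\lim_{N\to\infty}\Eb\Bigl[\mu_N^\eta\bigl(\phi(x)\le b_N+v(x/N)\text{ for every }x\in\Lambda_N\bigr)\Bigr]
=E\Bigl[\exp\Bigl\{-C^*\int_Qe^{-\lambda^*v}d\cZ\Bigr\}\Bigr].
\end{equation}
\item The law of $\max_{x\in\Lambda_N}\phi(x)-b_N$ under $\mu_N^\eta$, regarded as a random probability measure on $\R$, converges in distribution under $\mathbb P$ for the weak topology.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $\ab$ is the stiffness: the mean of $V'(\nabla\phi)$ for the disordered interface with tilt $\xi$ is $\ab\xi+o(|\xi|)$. See Lemma \ref{stiff}. For the potential $V(t)=t^2/16$ used in \cite{Sak} we have $\ab=1/8$.
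\end{remark}

\begin{remark}
In particular $\max\phi/\log N\to\sigma/(\pi\ab)$ in the annealed sense. Thus the law of large numbers of \cite{Sak} has a four-dimensional counterpart, in contrast with the example for $d\le3$ in \cite[Appendix A.2]{Sak}.
\end{remark}

\begin{remark}
Condition $(A)$ covers the cases $(\widetilde A)$ and $(A_\alpha)$, $1<\alpha\le2$, of \cite{Sak}. Here $(A_\alpha)$ means $\log\mathbb P(\eta(0)\ge r)\sim-c_\alpha r^\alpha$, and $(\widetilde A)$ means that the tail is lighter than every Gaussian tail. The conclusion is false if $\alpha<1$, and also if $\alpha=1$ and $c_1\sigma$ is small. See Appendix A.2.
\end{remark}

\subsection{On the result and strategy of the proof}

Let $G_D$ be the inverse of $-\Delta$ with zero values outside $D$, and let $G_N=G_{\Lambda_N}$. For quadratic $V$ the mean height is a multiple of the weighted sum $G_N\eta$. For general $V$ the weights depend on $\eta$, which is the obstacle pointed out in \cite[Section 1.3]{Sak}. Our proof has three steps.

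First we show that
\begin{equation}\label{dec}
\phi=\ab^{-1}G_N\eta+\psi,
\end{equation}
where $\psi(x)$ has bounded moments and is determined, up to an error $r^{-\delta}$ in every $L^p$, by the randomness in $\Lambda_r(x)$. As in \cite{DHP}, we use the coupling of Langevin dynamics of Funaki and Spohn \cite{FS} and the Nash--Aronson estimate. The use of homogenization for gradient models goes back to \cite{NS}, and our comparison with tilted dynamics is in the spirit of \cite{AD} and of the div-curl lemma. We probe the interface in a box of size $r$ with a deterministic field which produces slopes slightly larger than $1/r$. The response is then much larger than the fluctuations of the height, but the slopes are so small that Nash's H\"older estimate makes the response linear.

The error in this local approximation of $\psi$ is not uniformly small on $\Lambda_N$, and the maximizer is an atypical point. In the second step we therefore replace the maximum by $\beta^{-1}\log\sum_xe^{\beta\phi(x)}$. We show that an event of scale $r$ whose probability is smaller than every power of $r$ remains unlikely around a point sampled with weights $e^{\beta\phi(x)}$. Hence $\psi$ may be replaced by a field whose range does not depend on $N$. An interpolation then replaces the long range part of $G_N\eta$ by a Gaussian field \emph{independent} of the rest. It is of the type used in \cite{CH}, \cite{Ch}, \cite{CCK}, and its error is uniform in $N$ because the Green function of $\Z^4$ belongs to $\ell^3$.

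What remains is a Gaussian log-correlated field plus an independent non-Gaussian field of finite range. In the third step we reduce this to a theorem of Bertacco and Hairer \cite{BH} on supercritical multiplicative chaos, which extends \cite{MRV}, and we let $\beta\to\infty$. A related reduction for mollified Gaussian fields appears in \cite{BH2}. The Gaussian results which we use are stated in Proposition \ref{gauss}.

\subsection{Discussion}

\noindent{\em Exponential tails}:
Under $(A_1)$ single large values of $\eta$ produce spikes of order $\log N$, which compete with the log-correlated part. We expect Theorem \ref{thm1} to persist for large $c_1$, and a subcritical chaos to replace $\cZ$ below a threshold. We do not prove this.

\medskip
\noindent{\em Asymmetric disorder}:
Symmetry is used to know that the height and $V'(\nabla\phi)$ have mean zero. For a centered but asymmetric field one would first have to control the annealed mean height, a problem raised in \cite{DHP}.

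\bigskip
Sections 2, 3 and 4 contain the three steps. The Appendix contains covariance estimates and the case of heavier tails. The letters $C,c$ denote positive constants which may change from line to line. They do not depend on $N$, nor on boxes, sites or scales unless this is indicated. For a random variable $\|\cdot\|_p$ is the $L^p$ norm, and for a function on sites or bonds it is the $\ell^p$ norm.

\section{Approximation by weighted sums of i.i.d.\ random variables}

\subsection{Langevin dynamics}

A \emph{box} is a product of four nonempty finite integer intervals. It is an \emph{$r$-box} if each interval has at most $2r+1$ points. An \emph{environment} is a measurable function $a(t,e)\in[c_-,c_+]$. Let $P_a(t,x;s,y)$ be the fundamental solution of $\partial_t+\nabla^*a\nabla$ on $\Z^4$, and $P^D_a$ the one with zero values outside $D$. Then $0\le P_a^D\le P_a$ and $\sum_yP_a(t,x;s,y)=1$.

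\begin{prop}[{\cite[Appendix B]{GOS}, \cite[Section 4]{DD}}]\label{nash}
There are $C,c>0$ and $\alpha_0\in(0,1)$ such that for every environment,
\begin{equation}\label{NA}
P_a(t,x;t-s,y)\le C(1+s)^{-2}\exp\{-c|x-y|/\sqrt{1+s}\},\qquad s\ge0 .
\end{equation}
Moreover, let $D$ be a box or $\Z^4$ and let $x\in D$. If $u$ vanishes outside $D$ and $(\partial_t+\nabla^*a\nabla)u=0$ in $[t-r^2,t]\times(D\cap\Lambda_r(x))$, then
\begin{equation}\label{Hol}
|u(t,x)-u(t,x')|\le C\Bigl(\frac{|x-x'|}r\Bigr)^{\alpha_0}\sup_{[t-r^2,t]\times\Lambda_r(x)}|u|,\qquad x'\in\Lambda_r(x).
\end{equation}
\end{prop}

The references give (\ref{Hol}) for $D=\Z^4$. For a box, reflect $u$ oddly and $a$ evenly, repeatedly, in the lattice hyperplanes adjacent to $D$. The extension solves the equation in all of $\Lambda_r(x)$ and has the same supremum there. If $x'\notin D$, replace it by a point of these hyperplanes which is no farther from $x$.

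Let $B(\cdot,x)$, $x\in\Z^4$, be independent two-sided Brownian motions, independent of $\eta$. We write $E$ for the expectation over all randomness and $E_B$ for the expectation over $B$ only. In a box $D$ consider
\begin{equation}\label{lang}
d\phi(t,x)=\bigl\{-\nabla^*V'(\nabla\phi)(t,x)+\eta(x)\bigr\}dt+\sqrt2\,dB(t,x),\quad x\in D,\qquad\phi=0\text{ outside }D.
\end{equation}
The drift is Lipschitz and strongly monotone. Hence, for every $\eta$ and every continuous path $B$ of polynomial growth, the solutions started from $0$ at time $-T$ converge as $T\to\infty$ to a solution $\phi_D^\eta$ defined for all times. These solutions are jointly stationary in time, and given $\eta$ the law of $\phi^\eta_D(0,\cdot)$ is $\mu_D^\eta$. We omit the time when it is $0$, and we set $m_D^\eta=E_B\phi_D^\eta$. The symmetry $(\eta,B)\to(-\eta,-B)$ gives
\begin{equation}\label{sym}
E\phi_D^\eta(x)=0,\qquad EV'(\nabla\phi_D^\eta(e))=0 .
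\end{equation}
For any two fields, $V'(\nabla\phi)-V'(\nabla\phi')=a\nabla(\phi-\phi')$ with an environment $a$. So differences of solutions satisfy linear equations.

Set $g(x)=(1+|x|)^{-2}$. We call a function $U(\eta,B)$ of finitely many sites \emph{admissible} if for some $x\in\Z^4$,
\begin{equation}\label{adm}
|U(\eta',B+b)-U(\eta,B)|\le C_0\Bigl\{\sum_yg(x-y)|\eta'(y)-\eta(y)|+\|\partial_tb\|_{L^2(\R\times\Z^4)}\Bigr\}
\end{equation}
for all $\eta,\eta',B,b$. The constant $C_0$ will depend only on $c_\pm$ and $\sigma$. For a finite set $S$, let $E_S$ denote integration over the variables $\omega_y=(\eta(y),B(\cdot,y))$, $y\in S$.

\begin{lemma}\label{conc}
The variables $\phi_D^\eta(x)$, $m_D^\eta(x)$ and $G_D\eta(x)$ are admissible. If $U$ is admissible, $|S|\ge2$ and $|\lambda|\le\lambda_0$, then
\begin{equation}\label{expm}
E_S\,e^{\lambda(U-E_SU)}\le\exp\{C_{\lambda_0}\lambda^2\log|S|\}.
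\end{equation}
In particular $\|U-EU\|_p\le C_p\sqrt{\log|S|}$ if $U$ depends only on the sites of $S$.
\end{lemma}

\begin{proof}
By Duhamel's formula, the change of $\phi_D^\eta(x)$ in (\ref{adm}) is
\[
\int_0^\infty\sum_yP^D_a(0,x;-s,y)\bigl\{\eta'(y)-\eta(y)+\sqrt2\,\partial_tb(-s,y)\bigr\}ds
\]
for some environment $a$. By (\ref{NA}), $\int_0^\infty P_a\,ds\le Cg(x-y)$ and $\int_0^\infty\sum_yP_a^2\,ds\le C$. This proves the first assertion.

Gaussian concentration shows that integrating out $B(\cdot,y)$, $y\in S$, costs a factor $e^{C\lambda^2}$ in (\ref{expm}). Next integrate out the $\eta(y)$, $y\in S$, one at a time. Let $\eta'$ be an independent copy of $\eta$. By symmetrization and $(A)$, the site $y$ costs at most
\[
E\cosh\bigl(\lambda C_0g(x-y)|\eta(y)-\eta'(y)|\bigr)\le\exp\{C_{\lambda_0}\lambda^2g(x-y)^2\}.
\]
Since $\sum_{y\in S}g(x-y)^2\le C\log|S|$, we obtain (\ref{expm}). For the moment bound take $\lambda=\pm(\log|S|)^{-1/2}$.
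\end{proof}

The goal of this section is the following precise form of (\ref{dec}). Set
\[
\psi_D=\phi_D^\eta-\ab^{-1}G_D\eta,\qquad D_r(x)=\Lambda_N\cap\Lambda_r(x),
\]
where $\ab$ is defined in Lemma \ref{stiff}.

\begin{prop}\label{local}
There is $\delta>0$ such that for all $p<\infty$, all integers $N,r\ge1$ and all $x\in\Lambda_N$,
\[
\|\psi_{D_{2r}(x)}(x)-\psi_{D_r(x)}(x)\|_p\le C_p\,r^{-\delta}.
\]
\end{prop}

\subsection{The stiffness}

Fix $\theta\in C_c^\infty((-1,1)^4)$ with $\sum_{z\in\Z^4}\theta(\cdot-z)^2=1$. For an integer $\ell\ge1$ and $z\in\Z^4$ let $\theta_z=\theta((\cdot-z)/\ell)$. Let $\vartheta_z(e)$ be the average of $\theta_z^2$ over the two endpoints of $e$.

\begin{lemma}\label{cacc}
Let $(w,h,a)$ be stationary in time, where $a$ is an environment, and put $J=a\nabla w$. Assume that at every site where $\theta_z\ne0$, either $w\equiv0$ or $\partial_tw=-\nabla^*J+h$. If $\Var\,w\le v$ and $\Var\,h\le v\ell^{-4}$ at all sites, then
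\[
\frac{c_-}2\sum_e\vartheta_zE[(\nabla w)^2]\le\sum_e\vartheta_z\,E[J]\,E[\nabla w]+Cv\ell^2 .
\]
\end{lemma}

\begin{proof}
Write $\tilde w=w-Ew$, and similarly $\tilde J$ and $\tilde h$. Multiply the equation by $\theta_z^2\tilde w$, sum over the sites and take expectations. The time derivative disappears by stationarity, so
\[
E\sum_e\tilde J\,\nabla(\theta_z^2\tilde w)=E\sum_x\theta_z^2\tilde h\tilde w\le Cv\ell^2.
\]
We have $\nabla(\theta_z^2\tilde w)=\vartheta_z\nabla\tilde w+\hat w\nabla\theta_z^2$, where $\hat w$ is the average of $\tilde w$ over the endpoints. Also $|\nabla\theta_z^2|\le C\ell^{-1}\vartheta_z^{1/2}$ and $E\tilde J^2\le c_+^2E(\nabla w)^2$. Young's inequality gives
\[
\sum_e\vartheta_zE[\tilde J\nabla\tilde w]\le\frac{c_-}2\sum_e\vartheta_zE(\nabla w)^2+Cv\ell^2.
\]
It remains to use $c_-E(\nabla w)^2\le E[J\nabla w]=E[J]E[\nabla w]+E[\tilde J\nabla\tilde w]$.
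\end{proof}

Let $L\ge8$ be a power of $2$, and extend $(\eta,B)$ periodically from $(-L/2,L/2]^4$. We regard $\xi\in\R^4$ as the function on bonds which equals $\xi_i$ in direction $i$. Let $\chi^L_\xi$ be the periodic stationary solution of
\[
d\chi=\bigl\{-\nabla^*V'(\xi+\nabla\chi)-L^{-2}\chi+\eta\bigr\}dt+\sqrt2\,dB .
\]
Its law is invariant under space and time translations. Define $q_L(\xi)=EV'(\xi+\nabla\chi_\xi^L)\in\R^4$. By (\ref{NA}), the fundamental solution for differences is bounded at time lag $s$ by
\[
Ce^{-s/L^2}\bigl\{(1+s)^{-2}e^{-c|x-y|/\sqrt{1+s}}+L^{-4}\bigr\},
\]
where $|x-y|$ is the distance on the torus. So the proof of Lemma \ref{conc} applies, and $\Var\,\chi_\xi^L(x)\le C\log L$ uniformly in $\xi$.

\begin{lemma}\label{stiff}
There is $\ab\in[c_-,c_+]$ such that for all $L$ and $\xi$,
\begin{equation}\label{flux}
|q_L(\xi)-\ab\xi|\le C|\xi|\bigl\{(|\xi|L^{1-\alpha_0})^\nu+L^{-c}\bigr\}.
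\end{equation}
Moreover $q=\lim_Lq_L$ exists, and $q(\xi)=\ab\xi+o(|\xi|)$ as $\xi\to0$.
\end{lemma}

\begin{proof}
Fix a unit vector $\mathbf n$ and let $\dot\chi$ be the derivative of $\chi^L_\xi$ with respect to $\xi$ in the direction $\mathbf n$. It is bounded and periodic. With $a_\xi=V''(\xi+\nabla\chi_\xi^L)$, the function $w_\xi(t,x)=\mathbf n\cdot x+\dot\chi(t,x)$ satisfies
\begin{equation}\label{corr}
(\partial_t+\nabla^*a_\xi\nabla+L^{-2})w_\xi=L^{-2}\,\mathbf n\cdot x .
\end{equation}
Thus $w_\xi=\int_0^\infty L^{-2}e^{-s/L^2}u^s\,ds$, where $u^s(t,x)=\sum_yP_{a_\xi}(t,x;t-s,y)\,\mathbf n\cdot y$. By (\ref{NA}), $|u^s-\mathbf n\cdot x|\le C\sqrt{1+s}$. Applying (\ref{Hol}) with radius $\sqrt s$, after subtracting a constant, we get $|\nabla u^s|\le C(1+s)^{(1-\alpha_0)/2}$. Hence $|\nabla w_\xi|\le CL^{1-\alpha_0}$. Integrating in $\xi$ and using $(V)$,
\[
\|a_\xi-a_0\|_\infty\le C(|\xi|L^{1-\alpha_0})^\nu .
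\]

In the rest of this proof a dot denotes summation over the four directions. Testing (\ref{corr}) with $\dot\chi$ and using stationarity gives $E[\nabla w_\xi\cdot a_\xi\nabla w_\xi]\le E[\mathbf n\cdot a_\xi\nabla w_\xi]$. Since $E\nabla w_\xi=\mathbf n$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{ell}
c_-\le c_-E|\nabla w_\xi|^2\le E[\mathbf n\cdot a_\xi\nabla w_\xi]\le c_+ .
\end{equation}
Next test the equation $(\partial_t+\nabla^*a_\xi\nabla+L^{-2})(w_\xi-w_0)=-\nabla^*(a_\xi-a_0)\nabla w_0$ with $w_\xi-w_0$. This gives $E|\nabla(w_\xi-w_0)|^2\le C\|a_\xi-a_0\|_\infty^2$. As $Dq_L(\xi)\mathbf n=E[a_\xi\nabla w_\xi]$, we obtain $|Dq_L(\xi)-Dq_L(0)|\le C(|\xi|L^{1-\alpha_0})^\nu$.

Since $V$ is even, $q_L$ commutes with reflections and permutations of the coordinates. So $q_L(0)=0$ and $Dq_L(0)=\ab_L\,\mathrm{Id}$, with $\ab_L\in[c_-,c_+]$ by (\ref{ell}). Therefore
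\begin{equation}\label{fluxL}
|q_L(\xi)-\ab_L\xi|\le C|\xi|(|\xi|L^{1-\alpha_0})^\nu .
\end{equation}

Apply Lemma \ref{cacc} with $z=0$, $\ell=L/4$, $w=\chi_\xi^L-\chi_\xi^{2L}$ and $h=(2L)^{-2}\chi_\xi^{2L}-L^{-2}\chi^L_\xi$. Here $E\nabla w=0$, $EJ=q_L(\xi)-q_{2L}(\xi)$ and $v=C\log L$. Since $|EJ|^2\le c_+^2E(\nabla w)^2$, we get
\begin{equation}\label{dyad}
|q_L(\xi)-q_{2L}(\xi)|\le CL^{-1}\sqrt{\log L}.
\end{equation}
Taking $|\xi|=L^{-1+\alpha_0/2}$ in (\ref{fluxL}) and (\ref{dyad}) gives $|\ab_L-\ab_{2L}|\le CL^{-c}$. So $\ab=\lim\ab_L$ exists and (\ref{flux}) holds. The last assertion follows from (\ref{dyad}) and (\ref{flux}), with $L^{-1+\alpha_0/2}$ comparable to $|\xi|$.
\end{proof}

\subsection{Response to a small deterministic field}

In this subsection $r\ge2$, $D$ is an $r$-box, and $f:D\to\R$ is deterministic with
\[
\|f\|_\infty\le Ar^{-2},\qquad A:=r^{\alpha_0/2}.
\]
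Let $H^\eta(x,y)=\partial m^\eta_D(x)/\partial\eta(y)$. This is the covariance matrix of $\mu_D^\eta$, so it is symmetric.

\begin{lemma}\label{resp}
\begin{enumerate}[$(i)$]
\item For every $\eta\in\R^D$, $\ \|m_D^{\eta+f}-m_D^\eta-H^\eta f\|_\infty\le CAr^{-c}$.
\item $\|Em_D^{\eta+f}-\ab^{-1}G_Df\|_\infty\le CAr^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with two observations. Let $w$ be the bounded solution of $(\partial_t+\nabla^*a\nabla)w=f$ in $\R\times D$ which vanishes outside $D$. Then
\begin{equation}\label{wH}
|w(t,x)|\le CA,\qquad|w(t,x)-w(t,x')|\le CA(|x-x'|/r)^{\alpha_0},\qquad x,x'\in\Z^4 .
\end{equation}
Indeed $w(t,x)=\int_0^\infty\sum_yP_a^D(t,x;t-s,y)f(y)\,ds$. The integrand is bounded by $C\|f\|_\infty(1\wedge r^4s^{-2})$. By (\ref{Hol}) with radius $\sqrt{s/2}$, its $\alpha_0$-H\"older seminorm is at most $Cs^{-\alpha_0/2}$ times this bound. Integration in $s$ gives (\ref{wH}). If $a$ is stationary, then testing the equation with $w$ also gives
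\begin{equation}\label{wE}
c_-E\|\nabla w\|_2^2\le\sum_xf\,Ew\le CA^2r^2 .
\end{equation}

Secondly, suppose that $\varphi$ vanishes outside $D$ and satisfies the bounds (\ref{wH}). Then
\begin{equation}\label{interp}
\|\nabla\varphi\|_2\le CAr^{1-c}\quad\Longrightarrow\quad\|\varphi\|_\infty\le CAr^{-c'} .
\end{equation}
Indeed $\|\varphi\|_2\le CAr^{2-c}$ by Poincar\'e's inequality. Averaging over $\Lambda_{\rho r}(x)$ gives $|\varphi(x)|\le CA(\rho^{\alpha_0}+\rho^{-2}r^{-c})$, and we take $\rho=r^{-c/3}$.

\smallskip\noindent
\underline{\em Proof of $(i)$.}
For $s\in[0,1]$, the function $w_s=\partial_s\phi_D^{\eta+sf}$ is the solution considered above for the environment $a_s=V''(\nabla\phi_D^{\eta+sf})$. By (\ref{wH}), $|\nabla w_s|\le CAr^{-\alpha_0}$, and so $\|a_s-a_0\|_\infty\le Cr^{-\nu\alpha_0/2}$. Test the equation
\[
(\partial_t+\nabla^*a_s\nabla)(w_s-w_0)=-\nabla^*(a_s-a_0)\nabla w_0
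\]
with $w_s-w_0$, and use (\ref{wE}) with $E_B$ in place of $E$. We get $\|\nabla E_B(w_s-w_0)\|_2\le CAr^{1-c}$. By (\ref{interp}), $\|E_Bw_s-E_Bw_0\|_\infty\le CAr^{-c'}$. Since $E_Bw_s=H^{\eta+sf}f$, integration in $s$ proves $(i)$.

\smallskip\noindent
\underline{\em Proof of $(ii)$.}
We may assume $D\subset\Lambda_r$. Put $\phi=\phi_D^{\eta+f}$, $\overline\phi=E\phi$, $j=EV'(\nabla\phi)$ and $u=\ab^{-1}G_Df$. Taking expectations in (\ref{lang}) gives $\nabla^*j=f=\nabla^*\ab\nabla u$ in $D$. Therefore
\begin{equation}\label{orth}
\sum_e(j-\ab\nabla u)(\nabla\overline\phi-\nabla u)=0 .
\end{equation}
Apply (\ref{wH}) and (\ref{wE}) to $\phi-\phi_D^\eta$ and to $u$, and use (\ref{sym}). We see that $\overline\phi$ and $u$ satisfy (\ref{wH}), and that $j$, $\nabla\overline\phi$ and $\nabla u$ have $\ell^2$ norm at most $CAr$. Moreover, for parallel bonds $e,e'$ meeting $D$,
\begin{equation}\label{ureg}
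|\nabla u(e)|\le CA/r,\qquad|\nabla u(e)-\nabla u(e')|\le C(A/r)(|e-e'|/r)^{1/2}.
\end{equation}
To see this, extend $u$ by odd reflection, write $u=e^{r^2\Delta}u-\int_0^{r^2}e^{t\Delta}\Delta u\,dt$, and use the standard bounds $\|\nabla^ke^{t\Delta}\|_{\ell^\infty\to\ell^\infty}\le Ct^{-k/2}$ for $k=1,2$.

Let $\ell=\lceil rA^{-1/2}\rceil$ and let $L\in[8r,16r)$ be a power of $2$. There are at most $C(r/\ell)^4$ points $z\in\ell\Z^4$ such that $\vartheta_z\neq0$ on some bond meeting $D$. For these points we define a slope $\xi_z$ and a comparison field $\phi_z$:
\begin{itemize}
\item If $\Lambda_\ell(z)\subset D$, let $\xi_z=(u(z+e_i)-u(z))_{i\le4}$ and $\phi_z(t,x)=\xi_z\cdot x+\chi^L_{\xi_z}(t,x)$.
\item Otherwise let $\xi_z=0$ and $\phi_z=\phi_D^\eta$.
\end{itemize}
In both cases $E\nabla\phi_z=\xi_z$ and $EV'(\nabla\phi_z)=q_L(\xi_z)$. Lemma \ref{cacc} applies to $w=\phi-\phi_z$ with $v=C\log r$, where $h=f+L^{-2}\chi^L_{\xi_z}$ in the first case and $h=f$ in the second.

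For functions of $(z,e)$ put $(X,Y)=\sum_z\sum_{e\cap D\ne\emptyset}\vartheta_zXY$ and $\|X\|^2=(X,X)$. As $\sum_z\vartheta_z=1$, this is the usual scalar product for functions of $e$ alone. Summing the inequality of Lemma \ref{cacc} over $z$ and using Jensen's inequality, we get
\begin{equation}\label{dc}
\frac{c_-}2\|\nabla\overline\phi-\xi\|^2\le\bigl(j-q_L(\xi),\nabla\overline\phi-\xi\bigr)+CAr^2\log r .
\end{equation}
The points $z$ of the second kind involve at most $C\ell r^3$ bonds meeting $D$. Hence (\ref{ureg}) gives $\|\xi-\nabla u\|^2\le C(A/r)^2\ell r^3$. Since $|\xi_z|\le Cr^{-1+\alpha_0/2}$, (\ref{flux}) gives $|q_L(\xi_z)-\ab\xi_z|\le CAr^{-1-c}$. Thus
\[
\|\xi-\nabla u\|+\|q_L(\xi)-\ab\nabla u\|\le CAr^{1-c}.
\]
So the scalar product in (\ref{dc}) differs from (\ref{orth}) by at most $CA^2r^{2-c}$. It follows that $\|\nabla(\overline\phi-u)\|_2\le CAr^{1-c'}$, and (\ref{interp}) proves $(ii)$.
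\end{proof}

\subsection{Proof of Proposition \ref{local}}

We first claim that there is $c_0>0$ such that for every $r$-box $D$ and every deterministic $h:D\to[-1,1]$,
\begin{equation}\label{weak}
\Bigl\|r^{-4}\sum_xh(x)\psi_D(x)\Bigr\|_p\le C_p\,r^{-c_0},\qquad 2\le p<\infty .
\end{equation}
By the Brascamp--Lieb moment inequality \cite{BL}, the $L^p$ norm of $\sum_xh(\phi_D^\eta-m_D^\eta)$ is at most $C_p(\sum_xh\,G_Dh)^{1/2}\le C_pr^3$. So it is enough to estimate
\[
U(\eta)=r^{-4}\sum_xh(x)\bigl(m_D^\eta-\ab^{-1}G_D\eta\bigr)(x),
\]
which has mean zero. Let $f=Ar^{-2}h$. By the symmetry of $H^\eta$ and Lemma \ref{resp}, for every $\eta$,
\[
\Bigl|\frac{\partial U}{\partial\eta(y)}\Bigr|=\frac{|(H^\eta f-\ab^{-1}G_Df)(y)|}{Ar^2}\le\frac{CAr^{-c}+T_y(\eta)}{Ar^2},
\]
where $T_y(\eta)=|m_D^{\eta+f}(y)-Em_D^{\eta+f}(y)|+|m_D^\eta(y)|$. By Lemma \ref{conc}, $T_y$ is $C$-Lipschitz in $\eta(y)$ and $\|T_y\|_p\le C_p\sqrt{\log r}$. Hence resampling $\eta(y)$ changes $U$ by at most $C_pr^{-2-c_0}$ in $L^p$, with $c_0$ independent of $p$. The same bound holds for the martingale differences obtained by revealing the $\eta(y)$ one at a time. There are at most $Cr^4$ of them, and Burkholder's inequality gives (\ref{weak}).

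Now let $x\in\Lambda_N$. We may assume that $r$ is large, and that $r<2N$, since otherwise $D_{2r}(x)=D_r(x)$. The function $w=\phi^\eta_{D_{2r}(x)}-\phi^\eta_{D_r(x)}$ vanishes outside $\Lambda_N$ and solves a homogeneous linear equation in $D_r(x)$. By Lemma \ref{conc} and this equation, $w(t,y)$ and $\partial_tw(t,y)$ have $L^p$ norm at most $C_p\sqrt{\log r}$ for $y\in D_r(x)$. The same bound follows for the supremum of $|w(\cdot,y)|$ over a unit time interval. We need $Cr^6$ such suprema, and $p$ is arbitrary. Hence for every $\vare>0$,
\[
\Bigl\|\sup_{[-r^2,0]\times\Lambda_r(x)}|w|\Bigr\|_p\le C_{p,\vare}\,r^\vare .
\]
The same argument applies to the harmonic function $(G_{D_{2r}(x)}-G_{D_r(x)})\eta$.

Let $\rho=r^{1-c_0/8}$. By (\ref{Hol}) with $D=\Lambda_N$, the value of $\psi_{D_{2r}(x)}-\psi_{D_r(x)}$ at $x$ differs from its average over $D_\rho(x)$ by at most $C_{p,\vare}(\rho/r)^{\alpha_0}r^\vare$ in $L^p$. Since $|D_\rho(x)|\ge\rho^4$, (\ref{weak}) bounds this average by $C_p(r/\rho)^4r^{-c_0}=C_pr^{-c_0/2}$. The choice $\vare=\delta=\alpha_0c_0/16$ completes the proof.
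\qed

\section{Comparison of soft maxima}

Fix $\beta>0$. For a finite set $I$ and $\Phi\in\R^I$ define
\[
F(\Phi)=\frac1\beta\log\sum_{i\in I}e^{\beta\Phi_i},\qquad p_i(\Phi)=\partial_iF(\Phi)=\frac{e^{\beta\Phi_i}}{\sum_je^{\beta\Phi_j}} .
\]
For Theorem \ref{thm1} $(ii)$ we use a fixed number $n$ of replicas. They have the same $\eta$ and independent noises $B^1,\dots,B^n$, all of which are now included in $\omega_y$. Lemma \ref{conc} is unaffected. Constants may depend on $\beta$ and $n$, but never on $I$.

We normalize the fields by
\[
s_*=\frac{\sigma}{\sqrt8\,\pi\ab},\qquad\zeta=\frac\eta\sigma,\qquad K_N=\sqrt8\,\pi G_N .
\]
For $i=(l,x)\in\{1,\dots,n\}\times\Lambda_N$ let $\Phi_N(i)=\phi^\eta_{\Lambda_N}(x)/s_*$ and $\Psi_r(i)=\psi_{D_r(x)}(x)/s_*$, both built from $B^l$, and let $K_N\zeta(i)=K_N\zeta(x)$. Then $\Phi_N=K_N\zeta+\Psi_r$ for $r\ge2N$.

\subsection{Localization of the nonlinear part}

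\begin{lemma}\label{typ}
Let all $\Phi_i$, $i\in I$, be admissible. Let $|S|\ge2$ and let $U$ be a function of $\{\omega_y\}_{y\in S}$. Then for every $i$,
\[
E[p_i(\Phi)|U|]\le|S|^C\,\|U\|_2\,E[p_i(\Phi)] .
\]
\end{lemma}

\begin{proof}
Put $\overline p_j=p_j(E_S\Phi)$, $\tilde\Phi=\Phi-E_S\Phi$ and $T=\sum_j\overline p_je^{\beta\tilde\Phi_j}$. Then $p_i=\overline p_ie^{\beta\tilde\Phi_i}/T$. By (\ref{expm}) and convexity,
\[
E_ST\le|S|^C,\qquad E_ST^{-4}\le\sum_j\overline p_jE_Se^{-4\beta\tilde\Phi_j}\le|S|^C .
\]
The Cauchy--Schwarz inequality gives $(E_Sp_i^2)^{1/2}\le|S|^C\overline p_i$. Jensen's inequality gives
\[
E_Sp_i\ge\exp\{E_S\log p_i\}\ge\overline p_i/E_ST\ge|S|^{-C}\overline p_i.
\]
Hence $E_S[p_i|U|]\le(E_Sp_i^2)^{1/2}\|U\|_2\le|S|^{2C}\|U\|_2E_Sp_i$.
\end{proof}

\begin{prop}\label{trunc}
Let $I\subset\{1,\dots,n\}\times\Lambda_N$, possibly enlarged by one index at which all the fields vanish. Let $v\in\R^I$ be deterministic. Then for every integer $r\ge1$,
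\[
E|F(\Phi_N+v)-F(\Psi_r+K_N\zeta+v)|\le Cr^{-\delta/2},\qquad
E|F(\Phi_N+v)-F(K_N\zeta+v)|\le C .
\]
\end{prop}

\begin{proof}
By convexity, $|F(\Phi)-F(\Phi')|\le\sum_i(p_i(\Phi)+p_i(\Phi'))|\Phi_i-\Phi_i'|$. The three fields in the statement are admissible. Let $p_i$ be the weights of any one of them.

For $i=(l,x)$, the variable $U=\Psi_{2s}(i)-\Psi_s(i)$ depends only on the sites of $\Lambda_{2s}(x)$. By Proposition \ref{local}, the $L^2$ norm of $U1_{\{|U|>s^{-\delta/2}\}}$ decays faster than every power of $s$. Applying Lemma \ref{typ} to this variable, we get $E[p_i|U|]\le Cs^{-\delta/2}Ep_i$. Summation over $s=r,2r,4r,\dots$ and over $i$ proves the first bound. The second follows in the same way, using also $E[p_i|\Psi_1(i)|]\le CEp_i$.
\end{proof}

\subsection{Replacement of the linear part}

Let $\mathcal H$ be the set of $h\in C^3(\R)$ with $|h'|,|h''|,|h'''|\le1$. For a matrix $K=(K(i,y))_{i\in I,y\in\Z^4}$ put $[K]=\max_i\|K(i,\cdot)\|_3$. Since $g\in\ell^3(\Z^4)$, we have $\sup_N[K_N]<\infty$.

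\begin{lemma}\label{lind}
Let each $\Psi_i$ be admissible and depend only on the sites of some cube $\Lambda_r(x_i)$. Let $K,K'$ have finitely many nonzero entries and satisfy $[K],[K']\le C_1$. Let $\Gamma,\Gamma'$ be centered Gaussian vectors, independent of $\omega$, with covariances $\Sigma,\Sigma'$. Then for $h\in\mathcal H$,
\begin{multline*}
\bigl|Eh(F(\Psi+K\zeta+\Gamma))-Eh(F(\Psi+K'\zeta+\Gamma'))\bigr|\\
\le C_{r,C_1}[K-K']+C\max_{i,j}\bigl|(KK^T+\Sigma-K'K'^T-\Sigma')(i,j)\bigr| .
\end{multline*}
\end{lemma}

\begin{proof}
Put $H=h\circ F$, $J=K'-K$ and $K_s=K+sJ$ for $s\in[0,1]$. Let $\Gamma_s$ be an independent centered Gaussian vector with covariance $\Sigma_s=(1-s)\Sigma+s\Sigma'+s(1-s)JJ^T$. The last term is chosen so that
\begin{equation}\label{affine}
K_sK_s^T+\Sigma_s=(1-s)(KK^T+\Sigma)+s(K'K'^T+\Sigma').
\end{equation}
Let $\Phi=\Psi+K_s\zeta+\Gamma_s$. By Gaussian integration by parts,
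\begin{equation}\label{deriv}
\frac d{ds}EH(\Phi)=\sum_{i,y}J(i,y)E[\zeta(y)\partial_iH(\Phi)]+\frac12\sum_{i,j}\frac{d\Sigma_s}{ds}(i,j)\,E[\partial_{ij}H(\Phi)] .
\end{equation}

Fix $y$ and put
\[
k_j=|K_s(j,y)|+1_{\{y\in\Lambda_r(x_j)\}},\qquad R_{i,y}=p_i\Bigl(k_i^2+\sum_jp_jk_j^2\Bigr).
\]
We have $\partial_iH=h'(F)p_i$ and $\partial_jp_i=\beta p_i(1_{\{i=j\}}-p_j)$. Consequently
\begin{equation}\label{dH}
\sum_j|\partial_{ij}H|k_j^2+\sum_{j,m}|\partial_{ijm}H|k_jk_m\le CR_{i,y}.
\end{equation}
Let $\Phi^0$ be $\Phi$ with $\zeta(y)$ replaced by $0$. Then $\Phi_j-\Phi_j^0=\zeta(y)K_s(j,y)+e_j$, where
\[
|e_j|\le C|\zeta(y)|1_{\{y\in\Lambda_r(x_j)\}}\le C|\zeta(y)|(k_j\wedge k_j^2).
\]
As $k_j\le C_1+1$, the function $R_{i,y}$ varies by a factor at most $e^{C|\zeta(y)|}$ on the segment from $\Phi^0$ to $\Phi$. By Taylor's formula and (\ref{dH}), both
\[
\partial_iH(\Phi)-\partial_iH(\Phi^0)-\zeta(y)\sum_jK_s(j,y)\partial_{ij}H(\Phi^0)
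\quad\text{and}\quad
\sum_jK_s(j,y)\bigl(\partial_{ij}H(\Phi)-\partial_{ij}H(\Phi^0)\bigr)
\]
are bounded in absolute value by $Ce^{C|\zeta(y)|}R_{i,y}(\Phi^0)$. The variable $\zeta(y)$ is independent of $\Phi^0$ and has mean $0$, variance $1$ and all exponential moments. Hence
\begin{equation}\label{ibp}
\Bigl|E[\zeta(y)\partial_iH(\Phi)]-\sum_jK_s(j,y)E[\partial_{ij}H(\Phi)]\Bigr|\le CER_{i,y}(\Phi^0)\le C'ER_{i,y}(\Phi).
\end{equation}
The last step uses $R_{i,y}(\Phi)\ge e^{-C|\zeta(y)|}R_{i,y}(\Phi^0)$ and independence.

Insert (\ref{ibp}) in (\ref{deriv}). By H\"older's inequality, $\sum_y|J(i,y)|k_j(y)^2\le C_{r,C_1}[J]$ for all $i,j$. Since the $p_i$ sum to one, the total error is at most $C_{r,C_1}[J]$. The main terms add up to
\[
\frac12\sum_{i,j}\frac d{ds}(K_sK_s^T+\Sigma_s)(i,j)\,E[\partial_{ij}H(\Phi)].
\]
We conclude by (\ref{affine}) and $\sum_{i,j}|\partial_{ij}H|\le C$.
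\end{proof}

For real random variables define
\[
\dd(U,U')=\sup\{|Eh(U)-Eh(U')|;\ h\in\mathcal H,\ |h|\le1\}.
\]
Mollification shows that the bounded Lipschitz distance is at most $C\dd^{1/3}$. So $\dd$ is a complete metric for convergence in law. It is invariant under a common deterministic shift, and $\dd(U,U+c)\to0$ forces $c\to0$. This gives the following fact for deterministic $c_j$:
\begin{equation}\label{shift}
\text{if }\lim_{j\to\infty}\limsup_{N\to\infty}\dd(U_N,U+c_j)=0,\text{ then }c=\lim_jc_j\text{ exists in }\R\text{ and }U_N\Rightarrow U+c .
\end{equation}

We record two classical consequences of the purely Gaussian case of (\ref{deriv}); cf.\ \cite{Kah}. First, for continuous centered Gaussian fields $\Gamma,\Gamma'$ and a nonzero finite measure $\pi$ on a compact set, approximation by finite sums gives
\begin{equation}\label{kah}
\dd\Bigl(\frac1\beta\log\int e^{\beta\Gamma}d\pi,\ \frac1\beta\log\int e^{\beta\Gamma'}d\pi\Bigr)\le C\sup|\Sigma-\Sigma'| .
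\end{equation}
Here $\pi$ may also be random and independent of the fields. Secondly, for $h(t)=t$ the derivative (\ref{deriv}) equals $\frac\beta4\sum_{i,j}E[p_ip_j]\{E(\Gamma'_i-\Gamma'_j)^2-E(\Gamma_i-\Gamma_j)^2\}$. So for deterministic $v$,
\begin{equation}\label{SF}
EF(\Gamma+v)\le EF(\Gamma'+v)+\frac\beta4\max_{i,j}\bigl\{E(\Gamma_i-\Gamma_j)^2-E(\Gamma'_i-\Gamma'_j)^2\bigr\}.
\end{equation}

\section{Proof of Theorem \ref{thm1}}

\subsection{Gaussian log-correlated fields}

Set $\gamma=\sqrt8$, $\fb(t)=\gamma t-\frac3{2\gamma}\log t$ and $\fb_N=\fb(\log N)$. Then $b_N=s_*\fb_N$ and $\lambda^*=\gamma/s_*$. For $\beta>\gamma$ let $\kappa=\gamma/\beta$. Let $S_\kappa$ be a positive variable with $Ee^{-\lambda S_\kappa}=e^{-\lambda^\kappa}$, independent of everything else. Let $C_c^+(Q)$ be the set of nonnegative, nonzero continuous functions with compact support in $Q$.

We call $k=\overline k*\overline k$ a \emph{seed} if $k(0)=1$ and $\overline k$ is smooth, nonnegative, positive definite, radially non-increasing and supported in the ball of radius $1/2$ in $\R^4$. The associated $\star$-scale invariant field is the centered Gaussian field with
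\[
E[X_t(u)X_{t'}(u')]=\int_0^{t\wedge t'}k(e^s(u-u'))\,ds .
\]
We use the following special cases of known results.

\begin{prop}\label{gauss}
Let $X$ be associated with a seed.
\begin{enumerate}[$(i)$]
\item {\rm(\cite{DRSV1}, \cite{DRSV2})} As $t\to\infty$, the measures $\sqrt t\,e^{\gamma X_t(u)-4t}du$ converge vaguely in probability to a Radon measure $\cM$, which a.s.\ has full support.
\item {\rm(\cite[Theorem C]{BH}; \cite{MRV} for $W=0$)} Let $\beta>\gamma$. Let $W$ be a stationary random field on $\R^4$ with smooth paths, independent of $X$, whose restrictions to sets at distance more than $1$ are independent. Assume that $\sup_{[0,1]^4}(|W|+|\nabla W|)$ has all exponential moments. Then there is $c\in(0,\infty)$ such that for every nonnegative $f\in C_c(\R^4)$, as $t\to\infty$,
\[
e^{4t}\int f(u)\,e^{\beta\{X_t(u)+W(e^tu)-\fb(t)\}}du\ \Rightarrow\ \bigl(c\,\cM(f^\kappa)\bigr)^{1/\kappa}S_\kappa .
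\]
\item {\rm(\cite[Proposition 1.1]{DRZ})} For all large $N$ and all $U\subset\Lambda_N$, $z\ge1$, $y\ge0$,
\[
P\bigl(\max_{x\in U}X_{\log N}(x/N)\ge\fb_N+z-y\bigr)\le C(|U|/N^4)^{1/2}\,z\,e^{-\gamma(z-y)} .
\]
\end{enumerate}
\end{prop}

Assumption (A.0) of \cite{DRZ} holds in $(iii)$, because the variance is $\log N$ at every point and
\begin{equation}\label{Xinc}
E\bigl(X_{\log N}(x/N)-X_{\log N}(x'/N)\bigr)^2=2\log(1+|x-x'|)+O(1),\qquad x,x'\in\Lambda_N .
\end{equation}

The next lemma is proved in Appendix A.1. In it $G$ is the Green function of $-\Delta$ on $\Z^4$, and $X^\vare$, $\Xi_\vare$, $\omega$ are independent.

\begin{lemma}\label{cov}
There are seeds $k_\vare$, $\vare\in(0,1)$, with associated fields $X^\vare$, and finitely supported functions $K^R:\Z^4\to\R$, $R\ge1$, with $\|K^R-\sqrt8\pi G\|_3\to0$ as $R\to\infty$, such that the following holds. For every compact $Q_0\subset Q$ there is a function $\Theta(\vare)$, tending to $0$ with $\vare$, such that:
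\begin{enumerate}[$(i)$]
\item For $\rho<\vare$, the covariances of $\Xi_\rho$ and $X^\vare_{\log(\vare/\rho)}+\Xi_\vare$ differ by at most $\Theta(\vare)$ on $Q_0$.
\item Put $\Gamma_N=X^\vare_{\log(\vare N/R)}+\Xi_\vare$. For $N$ large, the covariances of $K_N\zeta$ and $K^R*\zeta+\Gamma_N(\cdot/N)$ differ by at most $\Theta(\vare)+C/R$ on $NQ_0\cap\Z^4$.
\end{enumerate}
Moreover, for all $x,x'\in\Lambda_N$,
\begin{equation}\label{Kinc}
E(K_N\zeta(x))^2\le\log N+C,\qquad E(K_N\zeta(x)-K_N\zeta(x'))^2\le2\log(1+|x-x'|)+C .
\end{equation}
\end{lemma}

We can now construct $\cZ$. Let $\cM^\vare$ be the measure associated with $X^\vare$ and let $\cZ^\vare=\vare^4e^{\gamma\Xi_\vare}\cM^\vare$. By Lemma \ref{cov} $(i)$, (\ref{kah}) with $\beta=\gamma$, and Proposition \ref{gauss} $(i)$,
\begin{equation}\label{Zeps}
\limsup_{\rho\to0}\dd\bigl(\gamma^{-1}\log\cZ_\rho(f),\ \gamma^{-1}\log\cZ^\vare(f)\bigr)\le C\Theta(\vare),\qquad f\in C_c^+(Q).
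\end{equation}
So the laws of $\log\cZ_\rho(f)$ form a Cauchy family, and $\cZ_\rho(f)$ converges in law to a variable in $(0,\infty)$ for every $f\in C_c^+(Q)$. Hence $\cZ_\rho$ converges in law to a Radon measure $\cZ$ on $Q$ of full support, and (\ref{Zeps}) holds with $\cZ$ in place of $\cZ_\rho$.

\subsection{The soft maximum in the bulk}

Fix $\beta>2\gamma$ and $z_1,\dots,z_n\in\R$. For $f\ge0$ on $\overline Q$ define
\[
F_{N,\beta}(f)=\frac1\beta\log\sum_{l=1}^n\sum_{x\in\Lambda_N}f(x/N)\,e^{\beta(\Phi_N(l,x)-z_l)}-\fb_N .
\]
We first transfer Proposition \ref{gauss} $(ii)$ to weights on the lattice.

\begin{lemma}\label{latt}
Fix $\vare$ and $R$. Let $\{w_x\}_{x\in\Z^4}$ be positive, stationary, finitely dependent and independent of $\Gamma_N$, with $E[w_0+w_0^{-1}]<\infty$. For every $\tau>0$ there is $c\in\R$ such that for all $f\in C_c^+(Q)$,
\[
\limsup_{N\to\infty}\dd\Bigl(\frac1\beta\log\sum_xf(x/N)w_xe^{\beta\Gamma_N(x/N)}-\fb_N,\ \frac{\log\cZ^\vare(f^\kappa)}\gamma+\frac{\log S_\kappa}\beta+c\Bigr)\le\tau+\frac{C_\vare}R .
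\]
\end{lemma}

\begin{proof}
A global random shift of the lattice would make the weights stationary on $\R^4$, but it would destroy finite dependence. We therefore shift the lattice independently in large cells.

Choose $R_1>4$ so that the restrictions of $w$ to sets at distance at least $R_1-4$ are independent. Let $\Pi$ be an independent Poisson process on $\R^4$ of intensity $\ell^{-4}$. For $p\in\Pi$ put
\[
\mathcal C_p=\{y\in p+\Z^4;\ |y-p|\le\ell^2\text{ and }|y-p|+R_1\le|y-p'|\text{ for all }p'\in\Pi\setminus\{p\}\}.
\]
By the triangle inequality these sets are at mutual distance at least $R_1$. Let $\mathcal G=\{\lfloor y\rfloor;\ y\in\bigcup_p\mathcal C_p\}$. A site $x$ belongs to $\mathcal G$ if its nearest point of $\Pi$ is within distance $\ell^2-2$ and the second nearest is farther by at least $R_1+4$. By scaling, $\inf_xP(x\in\mathcal G)\to1$ as $\ell\to\infty$. Hence
\[
w'_x=\ell^{-1}+(w_x\wedge\ell)1_{\{x\in\mathcal G\}}\quad\text{satisfies}\quad\sup_xE|w_x'-w_x|\to0 .
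\]
Let $\langle\cdot\rangle$ be the average with weights proportional to $f(x/N)e^{\beta\Gamma_N(x/N)}$. By independence, $E\langle|w'-w|\rangle\le\sup_xE|w'_x-w_x|$ and $E[\langle w\rangle^{-1}]\le E[w_0^{-1}]$. So $\langle w'\rangle/\langle w\rangle\to1$ in probability, uniformly in $N$ and $f$. We fix $\ell$ so large that replacing $w$ by $w'$ costs at most $\tau$.

Let $\varrho$ be a smooth probability density supported in the unit ball, and define $W_0$ by
\[
e^{\beta W_0(u)}=\ell^{-1}+\sum_{p\in\Pi}\sum_{y\in\mathcal C_p}(w_{\lfloor y\rfloor}\wedge\ell)\,\varrho(u-y).
\]
The law of $W_0$ does not change if each $p$ carries its own independent copy of $w$, indexed by $p+\Z^4$. Therefore $W_0$ is stationary on $\R^4$ and finitely dependent. It is smooth and bounded, with bounded derivatives.

There is a transport plan $\pi(dx,du)$ from $\sum_xw_x'\delta_x$ to $e^{\beta W_0(u)}du$ which is supported on $|x-u|\le3$: spread the mass $\ell^{-1}$ at $x$ over $x+[0,1)^4$, and the remaining mass at $\lfloor y\rfloor$ according to $\varrho(\cdot-y)$. Moving the arguments by at most $3/N$ changes the covariance of $\Gamma_N$ by at most $C_\vare/R+o(1)$. By (\ref{kah}) we may therefore replace the sum by
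\begin{equation}\label{moved}
\int f(x/N)e^{\beta\Gamma_N(u/N)}\pi(dx,du),
\end{equation}
at a cost $C_\vare/R+o(1)$. If $f(x/N)$ is replaced by $f(u/N)$, then (\ref{moved}) becomes
\[
I_N(f)=N^4\int f(u)e^{\beta\{\Gamma_N(u)+W_0(Nu)\}}du .
\]

Take $R_2\ge R/\vare$ larger than the range of $W_0$, and let $t=\log(N/R_2)$. Then $X^\vare_{\log(\vare N/R)}=X^\vare_t+X'(e^t\cdot)$, where $X'$ is an independent copy of $X^\vare_{\log(\vare R_2/R)}$. The field $W=X'+W_0(R_2\,\cdot)$ has a law which does not depend on $N$, and it satisfies the assumptions of Proposition \ref{gauss} $(ii)$. Apply that result to $fe^{\beta\Xi_\vare}$, conditionally on $\Xi_\vare$. Since $\fb_N-\fb(t)$ converges, we obtain
\[
e^{-\beta\fb_N}I_N(f)\Rightarrow e^{\beta c}\,\cZ^\vare(f^\kappa)^{1/\kappa}S_\kappa
\]
with $c\in\R$ independent of $f$. Finally, (\ref{moved}) differs from $I_N(f)$ by at most $o(1)I_N(f_1)$, where $f_1\in C_c^+(Q)$ equals $1$ near the support of $f$. By the last display, the ratio of (\ref{moved}) to $I_N(f)$ tends to $1$ in probability.
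\end{proof}

\begin{prop}\label{bulk}
There is $c_\beta=c_\beta(z_1,\dots,z_n)\in\R$ such that for every $f\in C_c^+(Q)$,
\begin{equation}\label{soft}
F_{N,\beta}(f)\Rightarrow\gamma^{-1}\log\cZ(f^\kappa)+\beta^{-1}\log S_\kappa+c_\beta .
\end{equation}
\end{prop}

\begin{proof}
Let $f$ be supported in a compact set $Q_0\subset Q$, and take $I=\{(l,x);f(x/N)>0\}$. By Proposition \ref{trunc} we may replace $\Phi_N$ by $\Psi_r+K_N\zeta$. By Lemma \ref{lind} and Lemma \ref{cov} $(ii)$ we may then replace $K_N\zeta$ by $K^R*\zeta+\Gamma_N(\cdot/N)$. Here we use that $\|G_N(x,\cdot)-G(\cdot-x)\|_3\to0$ uniformly in $x\in NQ_0$, which follows from monotonicity in the domain and dominated convergence.

For large $N$ we have $D_r(x)=\Lambda_r(x)$ on $NQ_0$. So the resulting sum is that of Lemma \ref{latt}, with
\[
w_x=\sum_{l=1}^n\exp\bigl\{\beta\bigl(\Psi_r(l,x)+K^R*\zeta(x)-z_l\bigr)\bigr\}
\]
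and $\Psi_r$ defined from the full cubes. These weights are stationary and finitely dependent. They have moments of all positive and negative orders by Lemma \ref{conc} and $(A)$.

Put $U_f=\gamma^{-1}\log\cZ(f^\kappa)+\beta^{-1}\log S_\kappa$. Using Lemma \ref{latt} and (\ref{Zeps}), we find $c=c(r,\vare,R,\tau)$, independent of $f$, with
\[
\limsup_{N\to\infty}\dd(F_{N,\beta}(f),U_f+c)\le Cr^{-\delta/2}+C\Theta(\vare)+C_r\|K^R-\sqrt8\pi G\|_3+\frac{C_\vare}R+\tau .
\]
The right hand side is arbitrarily small if we choose first $r,\vare,\tau$ and then $R$. By (\ref{shift}), the convergence (\ref{soft}) holds with one constant for all $f$ supported in $Q_0$. As $Q_0$ is arbitrary, the constant is the same for all $f$.
\end{proof}

\subsection{The boundary layer}

\begin{lemma}\label{bdry}
Let $\beta>2\gamma$ and $T\ge0$. If $N$ is large and $U\subset\Lambda_N$ satisfies $|U|\le e^{-2\gamma T}|\Lambda_N|$, then
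\[
E\log\Bigl(1+\sum_{x\in U}e^{\beta(\Phi_N(1,x)-\fb_N+T)}\Bigr)\le C .
\]
\end{lemma}

\begin{proof}
The left hand side is $\beta EF$ for the index set $U$ enlarged by one point with value $0$. We make three replacements, each of which decreases it by at most a constant. By Proposition \ref{trunc}, replace $\Phi_N$ by $K_N\zeta$. By Lemma \ref{lind} with $h(t)=t$, $K'=0$ and deterministic $\Psi$, replace $K_N\zeta$ by a Gaussian field with the same covariance. By (\ref{SF}), (\ref{Xinc}) and (\ref{Kinc}), replace this field by $Y(x)=X_{\log N}(x/N)$ for a fixed seed.

Let $\mathsf G_i$ be independent standard Gumbel variables. For deterministic $\Phi$, the variable $\max_i(\Phi_i+\mathsf G_i/\beta)$ has the law of $F(\Phi)+\mathsf G_1/\beta$. So it suffices to bound the expected positive part of
\[
M=\max_{x\in U}\bigl(Y(x)+\mathsf G_x/\beta\bigr)-\fb_N+T.
\]
Let $U_0=U$ and $U_j=\{x\in U;\mathsf G_x\ge\beta j\}$ for $j\ge1$. Then $E|U_j|\le e^{-\beta j}|U|$. Apply Proposition \ref{gauss} $(iii)$ to each $U_j$, conditionally on the Gumbel variables. For $z\ge1$ we get
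\[
P(M\ge z)\le\sum_{j\ge0}P\bigl(\max_{U_j}Y\ge\fb_N+z-T-j-1\bigr)
\le C\sum_{j\ge0}e^{-\gamma T-\beta j/2}\,z\,e^{-\gamma(z-T-j)}\le Cze^{-\gamma z}.
\]
This proves the lemma.
\end{proof}

Take $U=\Lambda_N$ and $T=0$. We see that $F_{N,\beta}(1)$ is tight from above. Since $c_\beta$ does not depend on $f$, letting $f\uparrow1$ in (\ref{soft}) shows that $\cZ(Q)<\infty$ a.s. For $T>0$, Markov's inequality gives
\[
P\Bigl(\sum_{x\in U}e^{\beta(\Phi_N(1,x)-\fb_N)}\ge e^{-\beta T/2}\Bigr)\le\frac CT .
\]
Thus the sites within distance $\vare N$ of $\Lambda_N^c$ contribute to $e^{\beta F_{N,\beta}(f)}$ an amount which tends to $0$ in probability, as $N\to\infty$ and then $\vare\to0$. Multiplying $f$ by cutoff functions which increase to $1$, we conclude that (\ref{soft}) holds for every positive continuous function $f$ on $\overline Q$.

\subsection{From the soft maximum to the maximum}

Let $v$ be continuous on $\overline Q$ and put
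\[
M_N=\max_{l,x}\{\Phi_N(l,x)-z_l-v(x/N)\}-\fb_N,\qquad F_\beta=F_{N,\beta}(e^{-\beta v}).
\]
Fix $\beta_0=3\gamma$. We have $e^{2\beta_0F_{2\beta_0}}\le e^{\beta_0M_N}e^{\beta_0F_{\beta_0}}$, and $\beta(F_\beta-M_N)$ is non-increasing in $\beta$. Hence for $\beta\ge\beta_0$,
\begin{equation}\label{sandwich}
0\le F_\beta-M_N\le\frac{\beta_0}\beta(F_{\beta_0}-M_N)\le\frac{2\beta_0}\beta(F_{\beta_0}-F_{2\beta_0}).
\end{equation}
The difference $F_{\beta_0}-F_{2\beta_0}$ is tight in $N$, by (\ref{soft}).

If $\mathsf E$ is an independent standard exponential variable, then $P(\kappa\log(S_\kappa/\mathsf E)\le z)=\exp\{-e^{-z}\}$. So $\beta^{-1}\log S_\kappa\Rightarrow\gamma^{-1}\mathsf G$ as $\beta\to\infty$, where $\mathsf G$ is a standard Gumbel variable independent of $\cZ$. Together with (\ref{soft}) and (\ref{sandwich}) this gives
\[
\lim_{\beta\to\infty}\limsup_{N\to\infty}\dd\Bigl(M_N,\ \gamma^{-1}\bigl\{\log\cZ(e^{-\gamma v})+\mathsf G\bigr\}+c_\beta\Bigr)=0 .
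\]
By (\ref{shift}), $c_\beta$ converges to a finite limit $c(z_1,\dots,z_n)$, which does not depend on $v$, and $M_N$ converges in law. The limit law has no atoms, so
\begin{equation}\label{final}
\lim_{N\to\infty}P(M_N\le0)=E\exp\bigl\{-e^{\gamma c(z_1,\dots,z_n)}\cZ(e^{-\gamma v})\bigr\}.
\end{equation}
Take $n=1$, $z_1=0$, and replace $v$ by $v/s_*$. This is (\ref{main}) with $C^*=e^{\gamma c(0)}$, and $(i)$ is proved.

For $(ii)$, let $\nu_N^\eta$ be the law of $\max\phi-b_N$ under $\mu_N^\eta$. The measures $\Eb\nu_N^\eta$ are tight by $(i)$, so the laws of the random measures $\nu_N^\eta$ are tight. Given $\eta$ the replicas are independent. Hence (\ref{final}) with $v=0$ shows that
\[
\Eb\Bigl[\prod_{l=1}^n\nu_N^\eta\bigl((-\infty,s_*z_l]\bigr)\Bigr]
\]
converges for all $n$ and $z_1,\dots,z_n$. This determines the moment measures $E[\nu^{\otimes n}]$ of any subsequential limit $\nu$. These determine the law of the random probability measure $\nu$, which proves $(ii)$.
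\qed

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{cov}}

Let $\varpi$ be a smooth, nonnegative, positive definite and radially non-increasing function, supported in the ball of radius $1/2$, with $\varpi(0)=1$. Put $\overline k_\vare(u)=e^{-|u|^2/2\vare^2}\varpi(u)$ and $k_\vare=\overline k_\vare*\overline k_\vare/\int\overline k_\vare^2$. This is a seed. As $\vare\to0$, $k_\vare(\vare u)$ tends to $e^{-|u|^2/4}$ in the Schwartz space, and both functions equal $1$ at the origin. Let $p_t(z)=(4\pi t)^{-2}e^{-|z|^2/4t}$. Then
\begin{equation}\label{star}
8\pi^2\int_{\rho_1^2}^{\rho_2^2}t\,p_t(z)\,dt=\int_{\rho_1}^{\rho_2}e^{-|z|^2/4\rho^2}\frac{d\rho}\rho
=\int_0^{\log(\rho_2/\rho_1)}k_\vare(e^s\vare z/\rho_2)\,ds+o(1)
\end{equation}
as $\vare\to0$, uniformly in $z$ and $0<\rho_1<\rho_2$.

By the strong Markov property at the exit time, $0\le p_t(u-u')-p_t^Q(u,u')\le C_{Q_0}$ on $Q_0$. Replacing $p^Q_t$ by $p_t$ for $t\le\vare^2$ therefore changes the covariance of $\Xi_\rho$ by at most $C_{Q_0}\vare^4$. Now (\ref{star}) with $\rho_1=\rho$ and $\rho_2=\vare$ gives $(i)$.

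Let $P_t$ and $P_t^N$ be the kernels of $e^{t\Delta}$ on $\Z^4$ and on $\Lambda_N$ with zero values outside. The covariance of $K_N\zeta$ is $8\pi^2\int_0^\infty tP_t^Ndt$. As above, $0\le P_t-P_t^N\le C_{Q_0}N^{-4}$ on $NQ_0$, by (\ref{NA}). So we may replace $P_t^N$ by $P_t$ for $t\le\vare^2N^2$, with error $C_{Q_0}\vare^4$. We split the integral into three ranges.

For $t\ge\vare^2N^2$, the expansion in sine functions shows that $N^4P^N_{N^2s}(x,x')-p_s^Q(x/N,x'/N)\to0$ uniformly in $x,x'$, with a bound $C_\vare e^{-cs}$ for $s\ge\vare^2$. This range gives the covariance of $\Xi_\vare(\cdot/N)$, up to an error which tends to $0$ as $N\to\infty$.

For $R^2\le t\le\vare^2N^2$, the local limit theorem $|P_t-p_t|\le Ct^{-3}$ (cf.\ \cite{LL}) allows us to replace $P_t$ by $p_t$ with error $CR^{-2}$. By (\ref{star}), this range gives the covariance of $X^\vare_{\log(\vare N/R)}(\cdot/N)$, up to an error which tends to $0$ with $\vare$.

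For $t\le R^2$, let $\lambda(p)=2\sum_i(1-\cos p_i)$, and let $\widetilde K^R\in\ell^2(\Z^4)$ have Fourier transform
\[
\Bigl(8\pi^2\int_0^{R^2}te^{-t\lambda(p)}dt\Bigr)^{1/2}.
\]
This range gives exactly the covariance of $\widetilde K^R*\zeta$. As $R\to\infty$ the Fourier transform increases to $\sqrt8\pi/\lambda(p)$, which belongs to $L^{3/2}([-\pi,\pi]^4)$. By the Hausdorff--Young inequality, $\|\widetilde K^R-\sqrt8\pi G\|_3\to0$. Let $K^R$ be the restriction of $\widetilde K^R$ to a finite set, chosen so large that the changes in the $\ell^3$ norm and in the covariance are at most $1/R$. This proves $(ii)$.

Finally we prove (\ref{Kinc}). We have $0\le G_N\le G$ and $G(z)=(4\pi^2|z|^2)^{-1}+O(|z|^{-3})$ (cf.\ \cite{LL}). So $8\pi^2\sum_{|z|\le\rho}G(z)^2=\log\rho+O(1)$ for $\rho\ge1$, which gives the first bound. For the second, let $\rho=|x-x'|\ge1$ and consider $8\pi^2\sum_y(G_N(x,y)-G_N(x',y))^2$. Since $(s-t)^2\le s^2+t^2$ for $s,t\ge0$, the sites with $|y-x|\le8\rho$ contribute at most $2\log\rho+C$. For the other sites, (\ref{Hol}) with radius $|y-x|/4$ gives
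\[
|G_N(x,y)-G_N(x',y)|\le C(\rho/|y-x|)^{\alpha_0}|y-x|^{-2},
\]
and their total contribution is bounded.
\qed

\subsection{Heavier tails}

Integration by parts under $\mu_N^\eta$ gives, for every $x\in\Lambda_N$,
\[
\eta(x)=E^{\mu_N^\eta}[\nabla^*V'(\nabla\phi)(x)]\le16c_+E^{\mu_N^\eta}[\max|\phi|].
\]
By (\ref{adm}), $\max|\phi|$ is a Lipschitz function of the noise, so its variance under $\mu_N^\eta$ is bounded uniformly in $N$ and $\eta$. Under $(A_\alpha)$ we have $\max_{\Lambda_N}\eta\sim(4\log N/c_\alpha)^{1/\alpha}$ in probability. By symmetry, with annealed probability at least $1/2-o(1)$,
\[
\max_{x\in\Lambda_N}\phi(x)\ge\frac{1-o(1)}{16c_+}\Bigl(\frac{4\log N}{c_\alpha}\Bigr)^{1/\alpha}.
\]
Hence $\max\phi-b_N$ is not tight for any $\ab\in[c_-,c_+]$ if $\alpha<1$, or if $\alpha=1$ and $c_1\sigma<\pi c_-/(4c_+)$.

\begin{thebibliography}{99}\small
\bibitem{AD} S. Armstrong and P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, Electron. J. Probab. 29 (2024).
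\bibitem{BW} D. Belius and W. Wu, Maximum of the Ginzburg--Landau fields, Ann. Probab. 48 (2020).
\bibitem{BH} F. Bertacco and M. Hairer, How does the supercritical GMC converge?, arXiv:2504.06956.
\bibitem{BH2} F. Bertacco and M. Hairer, Uniqueness of supercritical Gaussian multiplicative chaos, arXiv:2504.07552.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976).
\bibitem{CH} P. Carmona and Y. Hu, Universality in Sherrington--Kirkpatrick's spin glass model, Ann. Inst. H. Poincar\'e Probab. Statist. 42 (2006).
\bibitem{Ch} S. Chatterjee, A simple invariance theorem, arXiv:math/0508213.
\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato, Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors, Ann. Statist. 41 (2013).
\bibitem{CK12} C. Cotar and C. K\"ulske, Existence of random gradient states, Ann. Appl. Probab. 22 (2012).
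\bibitem{CK15} C. Cotar and C. K\"ulske, Uniqueness of gradient Gibbs measures with disorder, Probab. Theory Related Fields 162 (2015).
\bibitem{D23} P. Dario, Convergence to the thermodynamic limit for random-field random surfaces, Ann. Appl. Probab. 33 (2023).
\bibitem{DHP} P. Dario, M. Harel and R. Peled, Random-field random surfaces, Probab. Theory Related Fields 186 (2023).
\bibitem{DD} T. Delmotte and J.-D. Deuschel, On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model, Probab. Theory Related Fields 133 (2005).
\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, Ann. Probab. 45 (2017).
\bibitem{DRSV1} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, Ann. Probab. 42 (2014).
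\bibitem{DRSV2} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation, Comm. Math. Phys. 330 (2014).
\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Comm. Math. Phys. 185 (1997).
\bibitem{GLZ} H. Ge, X. Li and J. Zhao, Full extremal process in four-dimensional membrane model, arXiv:2507.19554.
\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, Ann. Probab. 29 (2001).
\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, Ann. Sci. Math. Qu\'ebec 9 (1985).
\bibitem{Kurt} N. Kurt, Maximum and entropic repulsion for a Gaussian membrane model in the critical dimension, Ann. Probab. 37 (2009).
\bibitem{LL} G. F. Lawler and V. Limic, Random Walk: A Modern Introduction, Cambridge University Press, 2010.
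\bibitem{MRV} T. Madaule, R. Rhodes and V. Vargas, Glassy phase and freezing of log-correlated Gaussian potentials, Ann. Appl. Probab. 26 (2016).
\bibitem{NS} A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997).
\bibitem{Sak} H. Sakagawa, Maximum of the Gaussian interface model in random external fields, arXiv:2307.12583.
\bibitem{Sch} F. Schweiger, The maximum of the four-dimensional membrane model, Ann. Probab. 48 (2020).
\bibitem{SWZ} F. Schweiger, W. Wu and O. Zeitouni, Tightness of the maximum of Ginzburg--Landau fields, preprint (2024).
\bibitem{WZ} W. Wu and O. Zeitouni, Subsequential tightness of the maximum of two dimensional Ginzburg--Landau fields, Electron. Commun. Probab. 24 (2019).
\end{thebibliography}

\end{document}
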